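\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathscr H}
\newcommand{\FF}{\mathscr F}
\newcommand{\GG}{\mathscr G}
\newcommand{\RR}{\mathscr R}
\newcommand{\D}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal Strong Approximations for Empirical Processes\\ in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sum of independent vectors in the unit ball of a Hilbert space can be coupled with a Gaussian vector so that the error is subexponential in every direction, with a universal constant. We prove this and derive uniform Gaussian strong approximations that hold for every distribution of the data. First, VC-type classes of $s$-smooth functions of $d$ variables admit the rate $n^{-s/d}\sqrt{\log n}+n^{-1/2}\log n$, with an extra $\sqrt{\log n}$ only when $d$ is odd and $s=d/2$. Cattaneo and Yu obtained the case $s=1$ under conditions on the distribution. The univariate rate $n^{-1/2}\log n$ of Koml\'os, Major and Tusn\'ady thus holds in every dimension when $s>d/2$. We show that neither term can be improved. Second, for an arbitrary VC-type class, a determinant gives the best distribution-free rate up to a factor $\log^2n$. Third, the $d$-variate empirical distribution function admits the rate $n^{-1/2}(\log n)^{d+1}$. Kernel density and local polynomial estimators serve as applications.
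\end{abstract}

\section{Introduction}

Let $x_1,\dots,x_n$ be i.i.d.\ with law $P$ on a standard Borel space $\X$, and consider the empirical process
\[
X_n(h)=\frac1{\sqrt n}\sum_{i=1}^n\big(h(x_i)-\E[h(x_i)]\big),\qquad h\in\HH,
\]
where the class $\HH$ may change with $n$. A uniform Gaussian strong approximation is a sequence of centered Gaussian processes $Z_n$, having the covariance of $X_n$ and defined together with the data, such that
\begin{equation}\label{eq:SA}
\|X_n-Z_n\|_\HH=\sup_{h\in\HH}|X_n(h)-Z_n(h)|=O(\varrho_n)\qquad\text{a.s.}
\end{equation}

For the univariate distribution function, Koml\'os, Major and Tusn\'ady \cite[KMT below]{KMT} obtained the optimal rate $\varrho_n=n^{-1/2}\log n$. For VC-type classes of bounded variation on $[0,1]^d$, $d\ge2$, Rio \cite{Rio} obtained $n^{-1/(2d)}\sqrt{\log n}$. Cattaneo and Yu \cite[Theorem 1 and Corollary 2]{CY} showed that a Lipschitz condition improves this to
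\begin{equation}\label{eq:CY}
\varrho_n=n^{-1/d}\sqrt{\log n}+n^{-1/2}\log n .
\end{equation}
These multivariate results have two limitations.
\begin{enumerate}
\item They approximate $h$ by piecewise constant functions in order to couple binomial counts, so smoothness beyond Lipschitz gives no gain. It is left open in \cite{CY} whether \eqref{eq:CY} is optimal, and whether smoother classes attain the KMT rate when $d\ge3$.
\item They require a regular change of variables that makes $P$ uniform on the relevant part of its support. Results for general $P$ and general VC-type classes are much slower.
\end{enumerate}

We remove both limitations with one coupling inequality, Theorem \ref{thm:main}, in which the dimension does not appear. Section \ref{sec:general} states it and uses it to determine the distribution-free rate of every VC-type class up to a factor $\log^2n$. Section \ref{sec:holder} treats VC-type classes of H\"older smoothness $s>0$. For every $P$ on $[0,1]^d$, it gives
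\begin{equation}\label{eq:new}
\varrho_n=n^{-s/d}\sqrt{\log n}+n^{-1/2}\log n,
\end{equation}
unless $d$ is odd and $s=d/2$, where we obtain only $n^{-1/2}(\log n)^{3/2}$. Section \ref{sec:residual} gives the analogue for residual-based processes. Section \ref{sec:lower} shows that both terms of \eqref{eq:new} are necessary. In particular, \eqref{eq:CY} is optimal for Lipschitz classes when $d\ge3$, including its logarithm. All proofs are in the Appendix.

\subsection{Related Literature}

Multivariate versions of the KMT construction are developed in \cite{Tusnady,Massart,Koltchinskii,Rio,CY}, and Beck \cite{Beck} proved lower bounds by discrepancy methods. For general classes with covering exponent $v$, the known Gaussian rates are, up to logarithms, $n^{-1/(2+5v)}$ \cite{BM} and $n^{-1/(6+2v)}$ \cite{CMU}. The latter paper also surveys the available couplings. Corollary \ref{cor:entropy} gives the optimal power $n^{-1/\max\{v,2\}}$.

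Theorem \ref{thm:main} is closest to recent Wasserstein central limit theorems. Following \cite{Zhai,EMZ,Bonis}, Fang, Su, Wang and Wang \cite{FSWW} bounded the Euclidean coupling error of a sum of bounded vectors by the square root of the dimension. Ruan \cite{Ruan} found one coupling whose error has bounded second moment along each vector of an eigenbasis of the covariance. Empirical processes require arbitrary directions and exponential tails, and those bounds give neither.

We borrow two tools from this literature. The first is the coupling by stochastic localization \cite{Eldan,EMZ}, in the form also used in \cite{Ruan}. The second is the Hermite expansion of the score by an exchangeable pair \cite{Bonis,FK}. The additional ingredients are an enlargement of the Gram matrix that dominates its entrywise powers, and a halving scheme that reduces general sums to sums with random signs.

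Theorem \ref{thm:main} is also a coupling analogue of subgaussian vector balancing \cite{Ban,BDGL}. Theorem \ref{thm:det} adapts the determinant bound of \cite{LSV} and its comparison with the $\gamma_2$ factorization norm in \cite{MNT}.

\section{Notation}

We write $|\cdot|$ for Hilbert norms, $|\cdot|_q$ for $\ell_q$ norms, $\|\cdot\|_p$ for the $L_p(\P)$ norm, and $\|\cdot\|_{P,2}$ for the $L_2(P)$ norm. Constants $C,c>0$ may change between lines. They are universal, except that in results on H\"older classes they may depend on $s$ and $d$.

A \emph{$P$-bridge} is a centered Gaussian process on $L_2(P)$ with covariance $\operatorname{Cov}_P$. On a VC-type class we use a version with uniformly continuous paths. The probability space is enlarged whenever needed. Our tail bounds give \eqref{eq:SA} by taking $t=2\log n$ and applying the Borel--Cantelli lemma.

\subsection{Main Definitions}

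\begin{defn}
A pointwise measurable class $\HH$ is \emph{VC-type} with constants $(M,A,v)$, where $A\ge e$ and $v>0$, if $|h|\le M$ for all $h\in\HH$ and
\[
N(\HH,\|\cdot\|_{Q,2},\delta M)\le(A/\delta)^v,\qquad 0<\delta\le1,
\]
for every probability measure $Q$. Here $N$ is the covering number. Put $\Lambda_n=(1+v)\log(An)$.
\end{defn}

Restricting $Q$ to finitely supported measures, as in \cite{CY}, changes only $A$.

\begin{defn}
A \emph{feature map} is a measurable map $\Phi$ from $\X$ into the unit ball of a separable Hilbert space. We write $f_\theta=\ip{\theta}{\Phi(\cdot)}$.
\end{defn}

\begin{defn}
The \emph{determinants} of $\HH$ are
\[
D_r=\sup\big|\det\big(h_k(z_l)-h_k(z_0)\big)_{k,l=1}^r\big|^{1/r},
\]
with the supremum over $h_1,\dots,h_r\in\HH$ and $z_0,\dots,z_r\in\X$. Put
\[
\D_n^-=\max_{r\le n}D_r,\qquad \D_n^+=\sum_{j\ge0:\,2^j\le n}D_{2^j}\le(1+\log_2n)\,\D_n^- .
\]
\end{defn}

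\begin{defn}
For $s>0$, let $q$ be the largest integer strictly below $s$. The \emph{H\"older class} $\mathcal C^s(b,M)$ consists of the functions $Mf((\cdot-w)/b)$ with $w\in\R^d$, where $f$ vanishes outside $[0,1]^d$, its derivatives of order at most $q$ are bounded by $1$, and those of order $q$ are $(s-q)$-H\"older with constant $1$.
\end{defn}

Thus $s=1$ is the Lipschitz case. By Whitney extension, a H\"older ball on $[0,1]^d$ consists of restrictions of functions in some $\mathcal C^s(3,M)$.

\section{General Empirical Process}\label{sec:general}

\begin{thm}\label{thm:main}
Let $\xi_1,\dots,\xi_n$ be independent random vectors in a separable Hilbert space with $|\xi_i|\le1$, and let $S=\sum_i(\xi_i-\E\xi_i)$. There is a centered Gaussian vector $G$ with the covariance of $S$ such that
\[
\|\ip\theta{S-G}\|_p\le Cp\,|\theta|\qquad\text{for all $\theta$ and all $p\ge1$}.
\]
Consequently, for every $P$ and every feature map, there is a $P$-bridge $Z_n$ such that
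\[
\|X_n(f_\theta)-Z_n(f_\theta)\|_p\le Cp\,|\theta|/\sqrt n\qquad\text{for all $\theta$ and all $p\ge1$}.
\]
\end{thm}

The growth in $p$ is optimal, by Theorem \ref{thm:lower}(iii). The proof starts with a sum $\sum_i\eps_iu_i$ of fixed vectors with random signs. The sum is observed through Gaussian noise of decreasing size, and the innovations of this observation define $G$. The error is an integral of Hermite series. Symmetry removes the quadratic Hermite term whose coefficient is not random, and the remaining terms are integrable once the Gram matrix dominates its entrywise powers. A general sum is then written as a signed sum plus half of a sum with twice as many terms, and this step is iterated.

To apply Theorem \ref{thm:main}, one approximates $\HH$ by functions $f_\theta$ with $|\theta|$ small. Doing so optimally gives the following two-sided result.

\begin{thm}\label{thm:det}
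Let $\HH$ be VC-type with constants $(M,A,v)$, and let $n\ge1$.
\begin{enumerate}
\item[(i)] For every $P$ there is a $P$-bridge $Z_n$ such that
\[
\P\Big[\|X_n-Z_n\|_\HH>C\,(\D_n^++M)\,\frac{t+\Lambda_n}{\sqrt n}\Big]\le Ce^{-t},\qquad t>0 .
\]
\item[(ii)] There is a $P$ such that every $P$-bridge $Z_n$ satisfies
\[
\P\Big[\|X_n-Z_n\|_\HH\ge\frac{\D_n^-}{13\sqrt n}\Big]\ge\frac12 .
\]
\end{enumerate}
\end{thm}

For a fixed class containing a nonconstant function, the two bounds differ by a factor $O(\log^2n)$. One logarithm is unavoidable, since half-lines have $\D_n^-=1$ and the KMT rate is optimal. We do not know whether the second is.

\subsection{Special Cases and Related Literature}

\begin{coro}[VC-type Bounded Functions]\label{cor:entropy}
Let $\HH$ be VC-type with fixed constants $(M,A,v)$. For every $P$, \eqref{eq:SA} holds with
\[
\varrho_n=\begin{cases}n^{-1/2}\log n&\text{if }v<2,\\ n^{-1/2}\log^2n&\text{if }v=2,\\ n^{-1/v}\log n&\text{if }v>2.\end{cases}
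\]
\end{coro}

No smoothness or total variation condition is imposed, and Theorem \ref{thm:lower}(ii) shows that the power of $n$ is optimal.

\begin{coro}[Distribution Functions]\label{cor:df}
Let $\HH=\{\mathbf 1(\cdot\le u):u\in\R^d\}$, with the coordinatewise order. For every $P$ on $\R^d$, \eqref{eq:SA} holds with $\varrho_n=n^{-1/2}(\log n)^{d+1}$.
\end{coro}

For the uniform law with $d\le2$, this is one logarithm weaker than \cite{KMT,Tusnady}. For $d\ge3$, the earlier rates known to us are polynomially slower. Up to logarithms, they are $n^{-1/(2d)}$ for the uniform law \cite{Massart,Rio} and $n^{-1/6}$ in general \cite{DMR}.

\section{H\"older Functions}\label{sec:holder}

Let $\X=\R^d$. Fix $b>0$, and let $\bar n\ge e$ be any number such that $nP(Q)\le\bar n$ for all cubes $Q$ of side $b$. This is the effective sample size, and $\bar n=\max\{n,e\}$ is always allowed. Define
\[
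\gamma=\begin{cases}
\bar n^{1/2-s/d}&\text{if }s<d/2,\\
\sqrt{\log\bar n}&\text{if $s=d/2$ and $d$ is even},\\
\log\bar n&\text{if $s=d/2$ and $d$ is odd},\\
1&\text{if }s>d/2 .
\end{cases}
\]

\begin{thm}\label{thm:holder}
Let $P$ be any law on $\R^d$, and let $\HH\subseteq\mathcal C^s(b,M)$ be VC-type with constants $(M,A,v)$. There is a $P$-bridge $Z_n$ such that
\[
\P\Big[\|X_n-Z_n\|_\HH>\frac{CM}{\sqrt n}\Big(\gamma\sqrt{t+\Lambda_n}+t+\Lambda_n\Big)\Big]\le Ce^{-t},\qquad t>0 .
\]
\end{thm}

For a fixed class this gives \eqref{eq:new}, with the exception noted there. The case $s=1$ is \eqref{eq:CY} with no condition on $P$. The bound measures localization by $b$ and $\bar n$, where \cite{CY} uses total variation constants. The proof applies Theorem \ref{thm:main} at every node of a dyadic tree, with piecewise polynomial features at the leaves.

\begin{example}[Kernel Density Estimation]
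Let $K$ be a compactly supported kernel of smoothness $s$, and let $\HH=\{b^{-d/2}K((\cdot-w)/b):w\in\mathcal W\}$ with $\mathcal W$ bounded. Suppose that $P$ has a bounded density, $b\le1$ and $nb^d\to\infty$. We may take $M=O(b^{-d/2})$ and $\bar n=O(nb^d)$. Also $\Lambda_n=O(\log n)$, because the functions depend on $w$ in a H\"older way. Outside the exceptional case,
\begin{equation}\label{eq:kde}
\varrho_n=(nb^d)^{-s/d}\sqrt{\log n}+(nb^d)^{-1/2}\log n .
\end{equation}
Any kernel with $s>d/2$ therefore attains the KMT rate $(nb^d)^{-1/2}\log n$, and then the density assumption is not needed. The rate in \cite{CY} is \eqref{eq:kde} with $s=1$, however smooth $K$ is.
\end{example}

Entire H\"older balls are not VC-type, but Theorem \ref{thm:main} applies to them directly.

\begin{coro}[H\"older Balls]\label{cor:ball}
Let $s>d$, and let $\HH$ consist of all functions in $\mathcal C^s(1,1)$ that vanish outside $[0,1]^d$. For every $P$ there is a $P$-bridge $Z_n$ with
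\[
\P\big[\|X_n-Z_n\|_\HH>C(1+t)/\sqrt n\big]\le e^{-t},\qquad t>0 .
\]
\end{coro}

For $s>d>2$ and uniform $P$, the rate in \cite[Remark 2]{CY} is $n^{-1/d+1/(2s)}$ up to logarithms.

\section{Residual-Based Empirical Process}\label{sec:residual}

Let $(x_i,y_i)\in\R^d\times\R$ be i.i.d., define $\gamma$ from the law of $x_i$, and let
\[
R_n(g,r)=\frac1{\sqrt n}\sum_{i=1}^ng(x_i)\big(r(y_i)-\E[r(y_i)\mid x_i]\big),\qquad(g,r)\in\GG\times\RR .
\]

\begin{thm}\label{thm:residual}
Let $\GG\subseteq\mathcal C^s(b,M)$ be VC-type with bound $M$, let $\RR$ be VC-type with bound $1$, and put $\Lambda_n=\Lambda_n(\GG)+\Lambda_n(\RR)$. For every law of $(x_i,y_i)$, there is a centered Gaussian process $Z_n$ with the covariance of $R_n$ such that, for all $t>0$,
\[
\P\Big[\|R_n-Z_n\|_{\GG\times\RR}>C\big(1+\D_n^+(\RR)\big)\frac{M}{\sqrt n}\Big(\gamma\sqrt{t+\Lambda_n}+t+\Lambda_n\Big)\Big]\le Ce^{-t}.
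\]
Moreover, $\D_n^+(\RR)\le2$ if $\RR$ is a singleton, and $\D_n^+(\RR)\le V(1+\log_2n)$ if every $r\in\RR$ has pointwise total variation at most $V$.
\end{thm}

\begin{example}[Local Polynomial Regression]
The linear term of a local polynomial estimator is $R_n(g_w,r)$, where $g_w(x)=b^{-d/2}\pi_w(u)K(u)$, $u=(x-w)/b$, and $\pi_w$ is a polynomial of fixed degree \cite[Section 4.1]{CY}. Assume the conditions of Example 1, and that the coefficients of $\pi_w$ are uniformly bounded. Then \eqref{eq:kde} holds for the conditional mean of a bounded outcome. For the conditional distribution function it holds with one more factor $\log n$.

The corresponding rate in \cite[Theorem 2]{CY} is $(nb^d)^{-1/(d+2)}$ up to logarithms, so the power improves already for $s=1$. That theorem also allows subexponential outcomes, which we do not treat.
\end{example}

\section{Lower Bounds}\label{sec:lower}

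\begin{thm}\label{thm:lower}
Let $P$ be uniform on $[0,1]^d$. The following hold for all large $n$ and every $P$-bridge $Z_n$ defined together with the data. The classes and the constants $c>0$ do not depend on $n$.
\begin{enumerate}
\item[(i)] For each $s>0$ there is a VC-type class $\HH\subseteq\mathcal C^s(1,1)$ with
\[
\P\big[\|X_n-Z_n\|_\HH\ge c\,n^{-s/d}\sqrt{\log n}\big]\ge1/2 .
\]
\item[(ii)] For each $v>0$ there is a VC-type class with exponent $v$ and $\P[\|X_n-Z_n\|_\HH\ge c\,n^{-1/v}]\ge1/2$.
\item[(iii)] If $h$ is bounded and has a nonzero third central moment, then
\[
\P\big[|X_n(h)-Z_n(h)|\ge c\,n^{-1/2}\log n\big]\ge1/n .
\]
\end{enumerate}
\end{thm}

For $s<d/2$, the rate \eqref{eq:new} is therefore optimal even in probability. For $s\ge d/2$, no smaller order can hold with summable failure probabilities. Part (iii) is a classical consequence of Cram\'er's expansion.

\appendix

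\section{Proof of Theorem \ref{thm:main}}

It suffices to consider $p\ge2$ and $|\theta|=1$. We use Bernstein's inequality in the following form \cite[Theorem 4.1]{Pinelis}. If $A_i$ are independent vectors in a Hilbert space and $|A_i|\le a$, then
\begin{equation}\label{eq:bern}
\Big\|\,\Big|\sum_i(A_i-\E A_i)\Big|\,\Big\|_p\le C\sqrt p\,\Big(\sum_i\E|A_i|^2\Big)^{1/2}+Cpa .
\end{equation}
For a positive semidefinite matrix $\Sigma$, put $\Gamma_\tau=\Sigma(I+\tau\Sigma)^{-1}$. Then
\begin{equation}\label{eq:Gamma}
0\preceq\Gamma_\tau\preceq I/\tau,\qquad \frac{d}{d\tau}\Gamma_\tau=-\Gamma_\tau^2,\qquad\int_0^\infty\Gamma_\tau^2\,d\tau=\Sigma .
\end{equation}

\subsection{Sums with Random Signs}

\begin{lem}\label{lem:signs}
Let $v_1,\dots,v_n$ be fixed vectors in a Euclidean space with $|v_i|\le1$. Independent uniform signs $\eps_i$ can be coupled with $G\sim\mathsf N(0,\sum_iv_iv_i^\top)$ so that $\|\ip\theta{\sum_i\eps_iv_i-G}\|_p\le Cp|\theta|$ for all $\theta$ and $p\ge2$.
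\end{lem}

\begin{proof}
\emph{Step 1: enlarging the Gram matrix.} Let $K^0_{ij}=\ip{v_i}{v_j}$ and $K_{ij}=1-(1-K^0_{ij})^{1/2}$. The power series of $1-\sqrt{1-x}$ has nonnegative coefficients and converges on $[-1,1]$. By Schur's product theorem, $K$ is positive semidefinite, and $K_{ii}\le1$.

Write $K^{\circ m}$ for the entrywise power. The definition gives $2K=K^0+K^{\circ2}$, so $K^0\preceq2K$ and $K^{\circ2}\preceq2K$. Schur's theorem and induction yield
\begin{equation}\label{eq:schur}
K^{\circ m}\preceq2^{m-1}K,\qquad m\ge1 .
\end{equation}
Choose vectors $u_i$ with Gram matrix $K$. Since $K^0\preceq2K$, a linear map of norm at most $\sqrt2$ sends each $u_i$ to $v_i$. It is therefore enough to prove the lemma for the $u_i$. We work in their span, where $\Sigma=\sum_iu_iu_i^\top$ is invertible.

\emph{Step 2: the coupling.} Let $S=\sum_i\eps_iu_i$, let $B$ be an independent standard Brownian motion, and put $Y_\tau=\tau S+B_\tau$. The value $Y_\tau$ is sufficient for $S$ given the path up to time $\tau$. Hence $m_\tau=\E[S\mid Y_\tau]$ is also the conditional mean given that path. By the innovations theorem \cite[Theorem 7.12]{LS}, $\tilde B_\tau=Y_\tau-\int_0^\tau m_u\,du$ is a standard Brownian motion. Define
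\[
G=\int_0^\infty\Gamma_\tau\,d\tilde B_\tau .
\]
Its law is $\mathsf N(0,\Sigma)$ by \eqref{eq:Gamma}. Integration by parts gives
\[
\int_0^T\Gamma_\tau\,d\tilde B_\tau=\Gamma_TY_T-\int_0^T\Gamma_\tau(m_\tau-\Gamma_\tau Y_\tau)\,d\tau ,
\]
and $\Gamma_TY_T\to S$ a.s. Also $S-\Gamma_\tau Y_\tau=(I+\tau\Sigma)^{-1}(S-\Sigma B_\tau)$. Therefore
\begin{equation}\label{eq:error}
\ip\theta{S-G}=\int_0^\infty\rho_\tau\,d\tau,\qquad
\rho_\tau=\E\Big[\sum_ia_i\big(\eps_i-\ip{u_i}{B_\tau}\big)\Bigm|Y_\tau\Big],
\end{equation}
where $a_i=a_i(\tau)=\ip{u_i}{\Sigma(I+\tau\Sigma)^{-2}\theta}$. We have $\sum_ia_iu_i=\Gamma_\tau^2\theta$, and so
\begin{equation}\label{eq:a}
a^\top Ka=|\Gamma_\tau^2\theta|^2\le\tau^{-4},\qquad
|a|^2=\ip\theta{\Sigma^3(I+\tau\Sigma)^{-4}\theta}\le\tau^{-3}.
\end{equation}
Jensen's and Khintchine's inequalities now give, for every $\tau$,
\begin{equation}\label{eq:large}
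\|\rho_\tau\|_p\le\sqrt p\,|a|+\sqrt{p\tau}\,|\Gamma_\tau^2\theta|\le2\sqrt p\,\tau^{-3/2}.
\end{equation}

\emph{Step 3: small $\tau$.} Flipping $\eps_i$ with $Y_\tau$ held fixed multiplies the joint density of $(\eps,Y_\tau)$ by
\[
L_i=\exp\big(-2\eps_i\ip{u_i}{B_\tau}-2\tau|u_i|^2\big)=\sum_{m\ge0}\frac{(-2\eps_i)^m}{m!}H_{i,m}.
\]
Here $H_{i,m}$ is the $m$th Wick power of $\ip{u_i}{B_\tau}$. It lies in the $m$th Wiener chaos, and $\E H_{i,m}H_{j,m}=m!\,\tau^mK_{ij}^m$.

It follows that $\E[\eps_iL_i\mid Y_\tau]=-\E[\eps_i\mid Y_\tau]$, that is, $\E[\eps_i\mid Y_\tau]=\E[\tfrac12\eps_i(1-L_i)\mid Y_\tau]$. The term $m=1$ of $\frac12\eps_i(1-L_i)$ is exactly $\ip{u_i}{B_\tau}$. Hence
\[
\rho_\tau=\E\Big[\sum_{m\ge2}\frac{(-2)^{m-1}}{m!}F_m\Bigm|Y_\tau\Big],\qquad F_m=\sum_ia_i\,\eps_i^{m+1}H_{i,m}.
\]
By hypercontractivity \cite[Theorem 5.10]{Janson}, $\|F\|_p\le p^{m/2}\|F\|_2$ for $F$ in the $m$th chaos. If $m\ge3$ is odd, $F_m$ contains no signs, and \eqref{eq:schur} and \eqref{eq:a} give
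\[
\|F_m\|_p\le p^{m/2}\big(m!\,\tau^m\,a^\top K^{\circ m}a\big)^{1/2}\le\sqrt{m!}\,(2p\tau)^{m/2}\,\tau^{-2}.
\]
If $m\ge2$ is even, apply Khintchine's inequality conditionally on $B_\tau$, and then Minkowski's inequality:
\[
\|F_m\|_p\le\sqrt p\,\Big(\sum_ia_i^2\|H_{i,m}\|_p^2\Big)^{1/2}\le\sqrt{m!}\,(p\tau)^{(m+1)/2}\,\tau^{-2}.
\]
For $\tau\le1/p$, both bounds are at most $\sqrt{m!}\,2^{m/2}p^{3/2}\tau^{-1/2}$. Summing over $m$ gives $\|\rho_\tau\|_p\le Cp^{3/2}\tau^{-1/2}$. With \eqref{eq:error} and \eqref{eq:large},
\[
\|\ip\theta{S-G}\|_p\le C\int_0^{1/p}p^{3/2}\tau^{-1/2}\,d\tau+2\int_{1/p}^\infty\sqrt p\,\tau^{-3/2}\,d\tau\le Cp.\qedhere
\]
\end{proof}

\subsection{Random Coefficients}

\begin{lem}\label{lem:random}
Let $w_1,\dots,w_n$ be independent random vectors, each with finitely many values, and with $|w_i|\le1$. Let $\Sigma=\sum_i\E w_iw_i^\top$. There is a coupling of $w=(w_i)$, independent uniform signs $\eps=(\eps_i)$, and $G\sim\mathsf N(0,\Sigma)$, in which each of $\eps$ and $G$ is independent of $w$, and
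\[
\Big\|\Big\langle\theta,\sum_i\eps_iw_i-G\Big\rangle\Big\|_p\le C_0\,p\,|\theta|\qquad\text{for all $\theta$ and $p\ge2$}.
\]
\end{lem}

\begin{proof}
Let $\hat\Sigma=\sum_iw_iw_i^\top$ and $\hat\Gamma_\tau=\hat\Sigma(I+\tau\hat\Sigma)^{-1}$. Take a Brownian motion $B$ independent of $w$, and set
\[
G=\int_0^\infty\Gamma_\tau\,dB_\tau,\qquad\hat G=\int_0^\infty\hat\Gamma_\tau\,dB_\tau .
\]
Given $w$, the law of $\hat G$ is $\mathsf N(0,\hat\Sigma)$. Draw $\eps$ given $(w,\hat G)$ according to the coupling of Lemma \ref{lem:signs}. Then $\eps$ is independent of $w$, and it remains to bound $\ip\theta{\hat G-G}$.

Given $w$, this variable is centered Gaussian with variance $V=\int_0^\infty|(\hat\Gamma_\tau-\Gamma_\tau)\theta|^2d\tau$. We have $\|\hat\Gamma_\tau-\Gamma_\tau\|\le1/\tau$ and
\[
\hat\Gamma_\tau-\Gamma_\tau=(I+\tau\hat\Sigma)^{-1}(\hat\Sigma-\Sigma)(I+\tau\Sigma)^{-1}.
\]
With $\theta_\tau=(I+\tau\Sigma)^{-1}\theta$, this gives
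\[
V\le p+\int_0^{1/p}|(\hat\Sigma-\Sigma)\theta_\tau|^2\,d\tau=p+\Big|\sum_i(A_i-\E A_i)\Big|^2 .
\]
Here $A_i$ is the function $\tau\mapsto\ip{w_i}{\theta_\tau}w_i$, viewed as an element of the vector-valued space $L_2[0,1/p]$. It satisfies $|A_i|\le p^{-1/2}$ and
\[
\sum_i\E|A_i|^2\le\int_0^\infty\ip\theta{\Sigma(I+\tau\Sigma)^{-2}\theta}\,d\tau\le1 .
\]
By \eqref{eq:bern}, $\|V^{1/2}\|_p\le C\sqrt p$. Hence $\|\ip\theta{\hat G-G}\|_p\le\sqrt p\,\|V^{1/2}\|_p\le Cp$.
\end{proof}

\subsection{Halving}

Suppose first that each $\xi_i$ takes finitely many values, and let $\Sigma=\operatorname{Cov}(S)$. We show by induction on $k\ge0$ that, for every $n$ and every such family, some coupling satisfies
\begin{equation}\label{eq:ind}
\|\ip\theta{S-G}\|_p\le2C_0p+C_12^{-k/2}\sqrt{np}\qquad\text{for all $|\theta|=1$ and $p\ge2$}.
\end{equation}
For $k=0$, take $G$ independent of $S$ and use Hoeffding's inequality, which fixes $C_1$.

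Assume \eqref{eq:ind} for $k$. Let $(\xi_i')$ be an independent copy of $(\xi_i)$, and let $S''$ be the centered sum of all $2n$ vectors. Couple these vectors with $G''\sim\mathsf N(0,2\Sigma)$ as in \eqref{eq:ind}. Put $w_i=(\xi_i-\xi_i')/2$, so that $\sum_i\E w_iw_i^\top=\Sigma/2$.

Given $(\xi,\xi',G'')$, draw $(\eps,G')$ from its conditional law given $w$ in Lemma \ref{lem:random}. Then $\eps$ is independent of $(\xi,\xi')$, and $G'\sim\mathsf N(0,\Sigma/2)$ is independent of $G''$. The vector $(\xi_i+\xi_i')/2+\eps_iw_i$ selects $\xi_i$ or $\xi_i'$ at random, so these $n$ vectors have the joint law of $(\xi_i)$. Their centered sum is $\sum_i\eps_iw_i+S''/2$, and we couple it with $G=G'+G''/2\sim\mathsf N(0,\Sigma)$. The error is at most
\[
C_0p+\tfrac12\big(2C_0p+C_12^{-k/2}\sqrt{2np}\big)=2C_0p+C_12^{-(k+1)/2}\sqrt{np}.
\]
This completes the induction. Taking $2^k\ge n$ proves the theorem for finitely valued vectors.

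In general, approximate each $\xi_i$ in $L_2$ by finitely valued functions of $\xi_i$ in the unit ball, and let $(S_k,G_k)$ be the resulting couplings. Then $S_k\to S$ in $L_2$. The Gaussian laws converge too: a Gaussian pair with the covariance of $(S_k,S)$ has the same mean square difference as $(S_k,S)$. The laws of $(S_k,G_k)$ are thus tight, and any limit point is a coupling that satisfies the moment bounds, by lower semicontinuity. We realize it with the given vectors by drawing $G$ from its conditional law given $S$.

For the last assertion, take $\xi_i=\Phi(x_i)$ and $Z_n(f_\theta)=\ip\theta G/\sqrt n$. This defines an isonormal process on the closed span of the centered $f_\theta$. Extend it by an independent isonormal process on the orthogonal complement among centered functions, and by zero on constants. \qed

\section{Proofs for Section \ref{sec:general}}

\subsection{Discretization}

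A VC-type class has an $M/\sqrt n$-net in $L_2(P)$ with at most $e^{C\Lambda_n}$ elements.

\begin{lem}\label{lem:mesh}
Let $\HH$ be VC-type, and let $\FF\subseteq\HH$ be a $2M/\sqrt n$-net with at most $e^{C\Lambda_n}$ elements. Suppose that a $P$-bridge satisfies $\sqrt n\,\|X_n(h)-Z_n(h)\|_p\le a\sqrt p+a'p$ for $h\in\FF$ and $p\ge2$. Then, with probability at least $1-Ce^{-t}$,
\[
\sqrt n\,\|X_n-Z_n\|_\HH\le Ca\sqrt{t+\Lambda_n}+C(a'+M)(t+\Lambda_n).
\]
\end{lem}

\begin{proof}
Markov's inequality with $p=2+t+\log|\FF|$ and a union bound handle $\FF$. Let $\HH'$ consist of the differences $h-h'$ of elements of $\HH$ with $\|h-h'\|_{P,2}<\sigma=3M/\sqrt n$. The maximal inequality for VC-type classes \cite[Corollary 5.1]{CCK} gives
\[
\E\|X_n\|_{\HH'}\le C\big(\sigma\sqrt{\Lambda_n}+M\Lambda_n/\sqrt n\big).
\]
By Talagrand's inequality \cite[Theorem 3.3.9]{GN}, with probability at least $1-e^{-t}$,
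\[
\|X_n\|_{\HH'}\le C\big(\E\|X_n\|_{\HH'}+\sigma\sqrt t+Mt/\sqrt n\big).
\]
Dudley's entropy bound and Gaussian concentration \cite[Chapter 2]{GN} give $\|Z_n\|_{\HH'}\le C\sigma\sqrt{t+\Lambda_n}$ with the same probability.
\end{proof}

\begin{lem}\label{lem:apply}
Let $\HH$ and $\FF$ be as in Lemma \ref{lem:mesh}. Suppose that for some feature map, each $h\in\FF$ can be written as $h=c_h+f_{\theta_h}+\rho_h$, where $c_h$ is a constant,
\[
|c_h|\le M,\qquad|\theta_h|\le\kappa,\qquad\|\rho_h\|_{P,2}\le\kappa/\sqrt n .
\]
Then some $P$-bridge satisfies $\P[\sqrt n\|X_n-Z_n\|_\HH>C(\kappa+M)(t+\Lambda_n)]\le Ce^{-t}$.
\end{lem}

\begin{proof}
Use Theorem \ref{thm:main} for $f_{\theta_h}$. Since $|\rho_h|\le2M+\kappa$, inequality \eqref{eq:bern} bounds $\sqrt n\|X_n(\rho_h)\|_p$ by $Cp(\kappa+M)$. Also $\sqrt n\|Z_n(\rho_h)\|_p\le\kappa\sqrt p$. Apply Lemma \ref{lem:mesh}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:det}}

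Part (i) follows from Lemma \ref{lem:apply} and the next lemma.

\begin{lem}\label{lem:factor}
For every $P$ and every finite $\FF\subseteq\HH$, the decomposition in Lemma \ref{lem:apply} exists with $\kappa=C(\D_n^++M)$.
\end{lem}

\begin{proof}
Write $D=\D_n^+$. If $D=0$, all functions are constant, so assume $D>0$. Fix $z_0\in\X$ and subtract $c_h=h(z_0)$ from each $h$. Then $|\det(h_k(z_l))_{k,l\le r}|\le D_r^r$ for all choices of functions and points. Choose a measurable $\pi:\X\to\X$ with finite range $T$ such that $|h-h\circ\pi|\le M/\sqrt n$ for $h\in\FF$. It suffices to work on $T$, with $P$ replaced by its image under $\pi$.

Let $\mathcal K$ be the set of $(\alpha,\beta)\in\R^\FF\times\R^T$ for which there are vectors $\theta_h$ and $\Phi(z)$ in some Euclidean space with
\[
|\theta_h|^2+\frac nD\,\|h-\ip{\theta_h}\Phi\|_{P,2}^2\le\alpha_h,\qquad|\Phi(z)|^2\le\beta_z .
\]
This set is convex, as one sees by taking direct sums of two systems with weights $\sqrt\lambda$ and $\sqrt{1-\lambda}$.

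We claim that for all probability vectors $\nu$ on $\FF$ and $\mu$ on $T$, some point of $\mathcal K$ satisfies $\sum_h\nu_h\alpha_h\le CD$ and $\sum_z\mu_z\beta_z\le CD$. Given the claim, no hyperplane separates $\mathcal K$ from the open orthant where all coordinates are below $2CD$. So $\mathcal K$ meets that orthant, and rescaling $\Phi$ and $\theta_h$ proves the lemma.

To prove the claim, put $\mu'=(\mu+P)/2$. On the supports of $\nu$ and $\mu'$, take the singular value decomposition
\[
h(z)=\sum_{k\ge1}\sigma_k\psi_k(h)\phi_k(z),\qquad\sigma_1\ge\sigma_2\ge\cdots,
\]
with $(\psi_k)$ orthonormal in $L_2(\nu)$ and $(\phi_k)$ orthonormal in $L_2(\mu')$. Extend these functions by zero, and let $E_r=\sum_{k\ge r}\sigma_k^2$. For independent $h_k\sim\nu$ and $z_l\sim\mu'$, the Cauchy--Binet formula gives
\[
D_r^{2r}\ge\E\det\big(h_k(z_l)\big)^2=r!\sum_{k_1,\dots,k_r\text{ distinct}}\sigma_{k_1}^2\cdots\sigma_{k_r}^2\ge r!\,E_r^r .
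\]
The last step holds because each successive index must avoid at most $r-1$ values. Thus $E_r\le eD_r^2/r$, and by the Cauchy--Schwarz inequality, $\sum_{r\le k<2r}\sigma_k\le\sqrt e\,D_r$.

Let $R$ be the largest power of two not exceeding $n$. Set $\theta_h=(\sqrt{\sigma_k}\psi_k(h))_{k<R}$ and $\Phi=(\sqrt{\sigma_k}\phi_k)_{k<R}$. Then
\[
\int|\theta_h|^2d\nu=\int|\Phi|^2d\mu'=\sum_{k<R}\sigma_k\le\sqrt e\,D,\qquad
\int\|h-\ip{\theta_h}\Phi\|_{\mu',2}^2\,d\nu=E_R\le\frac{2eD^2}n .
\]
Since $\mu\le2\mu'$ and $P\le2\mu'$, the claim follows.
\end{proof}

For part (ii), assume $\D_n^->0$. Choose $r\le n$ and a matrix $\mathbf A=(h_k(z_l)-h_k(z_0))_{k,l\le r}$ with $D=|\det\mathbf A|^{1/r}\ge\frac{12}{13}\D_n^-$. Let $P$ give mass $1/2$ to $z_0$ and mass $1/(2r)$ to each other $z_l$. Let $N\in\mathbb Z^r$ count the observations at $z_1,\dots,z_r$, and put $g=\sqrt n\,(Z_n(\mathbf 1_{\{z_l\}}))_{l\le r}$. Then
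\[
\sqrt n\,\|X_n-Z_n\|_\HH\ge|\mathbf A(N-\E N-g)|_\infty .
\]
Put $\sigma^2=n/(2r)\ge1/2$. The covariance of $g$ has the eigenvalue $\sigma^2$ with multiplicity $r-1$, and the eigenvalue $\sigma^2/2$ once. So the density of $g$ is at most $\sqrt2\prod_l\varphi_\sigma(y_l)$, where $\varphi_\sigma$ is the $\mathsf N(0,\sigma^2)$ density. Moreover, $\sum_{k\in\mathbb Z}\varphi_\sigma(y+k)\le1+\varphi_\sigma(0)<2$ for every $y$.

If $|\mathbf A(N-\E N-g)|_\infty\le D/12$, then $g$ lies in $\mathbb Z^r-\E N+B$, where $B=\mathbf A^{-1}[-D/12,D/12]^r$ has volume $6^{-r}$. This event has probability at most $\sqrt2\,2^r6^{-r}<1/2$. \qed

\subsection{Proofs of Corollaries \ref{cor:entropy} and \ref{cor:df}}

For Corollary \ref{cor:entropy}, fix $h_1,\dots,h_r$ and $z_0,\dots,z_r$. Let $Q$ give mass $1/2$ to $z_0$ and $1/(2r)$ to each other point. Order the functions so that each $h_k$ is the remaining function farthest in $L_2(Q)$ from its predecessors, at distance $\delta_k$. Then $h_1,\dots,h_k$ are $\delta_k$-separated, so $\delta_k\le2AMk^{-1/v}$.

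The rows of $h$ and $h'$ in the determinant differ in Euclidean norm by at most $3\sqrt r\,\|h-h'\|_{Q,2}$. Subtract from each row after the first the row of its nearest predecessor. Hadamard's inequality gives
\[
D_r\le6AM\sqrt r\,(r!)^{-1/(rv)}\le6AMe^{1/v}r^{1/2-1/v}.
\]
Sum over dyadic $r$ and apply Theorem \ref{thm:det}(i).

For Corollary \ref{cor:df}, cut each axis at the marginal quantiles of orders $k/n$, $1\le k<n$. This produces fewer than $2n$ ordered cells, each of which is a single point or an open interval of marginal mass at most $1/n$. Group consecutive cells into dyadic blocks at $\ell=1+\lceil\log_2(2n)\rceil$ scales. Each cell lies in $\ell$ blocks, and each initial run of cells is a disjoint union of at most $\ell$ blocks.

Let $\Phi$ be $\ell^{-d/2}$ times the vector of indicators of all products of $d$ blocks. Then $|\Phi|=1$. Every orthant differs by a set of mass at most $d/n$ from a product of initial runs, whose indicator is some $f_\theta$ with $|\theta|\le\ell^d$. Orthants form a VC-type class, so Lemma \ref{lem:apply} applies with $\kappa=\ell^d+\sqrt d$. \qed

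\section{Proofs for Sections \ref{sec:holder} and \ref{sec:residual}}

Let $z_i=(x_i,y_i)$ have law $P$, and define $X_n$ from the $z_i$. For a cube $Q\subseteq\R^d$, write $P(Q)=\P[x_i\in Q]$. Let $\mathbf e$ be a feature map of $z$ such that either $\mathbf e\equiv1$ or $\E[\mathbf e(z_i)\mid x_i]=0$.

\begin{lem}\label{lem:tree}
There is a $P$-bridge $Z_n$ such that, for all $h\in\mathcal C^s(b,M)$, $|\beta|\le1$ and $p\ge2$,
\[
\sqrt n\,\big\|(X_n-Z_n)\big(h\,\ip\beta{\mathbf e}\big)\big\|_p\le CM(\gamma\sqrt p+p).
\]
\end{lem}

\begin{proof}
By scaling, assume $b=M=1$. Let $\mathcal D_j$ be the half-open dyadic cubes of side $2^{-j}$, for $j\ge0$, and let $\mathcal D_{-1}=\{\R^d\}$. Let $J$ and $L$ be the least nonnegative integers with $2^{Jd}\ge\gamma^2$ and $2^{Ld}\ge\bar n$. Then $J\le L$. Each $h$ vanishes outside $2^d$ cubes of $\mathcal D_0$. Call these cubes, their dyadic subcubes and $\R^d$ \emph{active} for $h$.

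\emph{Step 1: piecewise polynomials.} Let $\Pi_j$ be the projection in $L_2(dx)$ onto functions that are polynomials of degree at most $\lfloor s\rfloor$ on each cube of $\mathcal D_j$. It reproduces these polynomials and is bounded in the supremum norm on each cube. Taylor's theorem therefore gives
\begin{equation}\label{eq:taylor}
\|h-\Pi_jh\|_\infty\le C2^{-js}.
\end{equation}
Put $f=\ip\beta{\mathbf e}\Pi_Lh$. The remainder $\ip\beta{\mathbf e}(h-\Pi_Lh)$ is bounded by $C\bar n^{-s/d}$ and vanishes off a set of probability at most $2^d\bar n/n$. By \eqref{eq:bern} and the Gaussian moment bound, it contributes at most $C(\gamma\sqrt p+p)$ for any bridge. It remains to treat $f$.

Fix an orthonormal basis of the polynomials of degree at most $\lfloor s\rfloor$ on $[0,1]^d$. Transport it to each cube of $\mathcal D_j$ by translation and dilation, without renormalizing, and let $\Psi_j(x)$ be the vector of all these functions. Then $|\Psi_j|\le C$. On a cube $Q\in\mathcal D_J$,
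\[
\Pi_Lh=\sum_{j=J}^L\ip{\alpha_j}{\Psi_j},
\]
where $\alpha_J$ represents $\Pi_Jh$ on $Q$, and $\alpha_j$ represents $(\Pi_j-\Pi_{j-1})h$ on $Q$ for $j>J$. We have $|\alpha_J|\le C$. By \eqref{eq:taylor}, for $j>J$,
\[
|\alpha_j|\le C2^{-Jd/2}c_j,\qquad c_j=2^{j(d/2-s)}.
\]
Put $\omega_j=c_j/\sum_{l=0}^Lc_l$. Then $\Phi=C^{-1}(\Psi_J,(\sqrt{\omega_j}\Psi_j)_{J<j\le L})$ is a feature map, and $\Pi_Lh=\ip\theta\Phi$ on $Q$, with
\begin{equation}\label{eq:leaf}
|\theta|^2\le C+C\sum_{J<j\le L}\frac{|\alpha_j|^2}{\omega_j}\le C+C2^{-Jd}\gamma^2\le C .
\end{equation}
Except when $s=d/2$ is an integer, the middle inequality follows from $\sum_{l\le L}c_l\le C\gamma$.

In that remaining case, $\omega_j=1/(L+1)$. We use the standard approximation bound
\[
\sum_{k\ge0}4^{ks}\|g-\Pi_kg\|_{L_2([0,1]^d)}^2\le C\|g\|_{W^{s,2}([0,1]^d)}^2 ,
\]
which is the spline characterization of $B^s_{2,2}=W^{s,2}$ \cite{DP}. Apply it to $g(u)=2^{Js}(h-T)(x_Q+2^{-J}u)$, where $x_Q$ is the lower corner of $Q$ and $T$ is the Taylor polynomial of $h$ at $x_Q$ of degree $s-1$. The derivatives of $g$ up to order $s$ are bounded by $C$. Hence $\sum_{j>J}|\alpha_j|^2\le C2^{-2Js}=C2^{-Jd}$, which gives \eqref{eq:leaf} because $L+1\le C\gamma^2$.

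\emph{Step 2: the coupling.} For $-1\le j\le J$, the \emph{level-$j$ label} of $z$ is the cube of $\mathcal D_j$ containing $x$. The level-$(J+1)$ label is $z$ itself. Let $\E_j$ be conditional expectation under $P$ given the level-$j$ label. For $Q\in\mathcal D_{j-1}$ with $0\le j\le J+1$ and $P(Q)>0$, let $f_Q$ be the restriction of $\E_jf-\E_{j-1}f$ to $\{x\in Q\}$. It vanishes unless $Q$ is active.

Up to an additive constant, $f_Q=\ip{\theta_Q}{\Phi_Q}$ with $|\theta_Q|\le C$, where $\Phi_Q$ is a feature map of the level-$j$ label that depends on neither $h$ nor $\beta$. Indeed, for $j\le J$, let $\Phi_Q$ be the vector of indicators of the children of $Q$. Then $\E_jf$ is bounded by $C$ and is nonzero on at most $2^d$ children. For $j=J+1$, take $\Phi_Q=\Phi\otimes\mathbf e$ and use \eqref{eq:leaf}.

Generate the labels of the sample one level at a time. Given the past, the $N_Q$ observations in $Q\in\mathcal D_{j-1}$ have i.i.d.\ level-$j$ labels. Independently for each $Q$, use Theorem \ref{thm:main} to couple these labels with a bridge $W_Q$ for their law. If $N_Q=0$, draw $W_Q$ independently.

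The conditional law of $W_Q$ given the past is fixed, so the $W_Q$ are independent. By orthogonality of martingale differences,
\[
Z_n(g)=\sum_Q\sqrt{P(Q)}\,W_Q(g_Q),\qquad g\in L_2(P),
\]
is a $P$-bridge. With $\Delta_Q=\sqrt{N_Q}-\sqrt{nP(Q)}$,
\begin{equation}\label{eq:split}
\sqrt n\,(X_n-Z_n)(f)=\sum_Q\Big(\sum_{i:x_i\in Q}f_Q(z_i)-\sqrt{N_Q}\,W_Q(f_Q)\Big)+\sum_Q\Delta_QW_Q(f_Q).
\end{equation}

\emph{Step 3: the two sums.} There are at most $C2^{Jd}\le C\gamma^2$ active cubes in \eqref{eq:split}. Ordered by level, the terms of the first sum are martingale differences with conditional $L_p$ norms at most $Cp$. Their conditional moment generating functions are thus at most $e^{C\lambda^2}$ for $|\lambda|\le c$. It follows that the first sum has $L_p$ norm at most $C(\gamma\sqrt p+p)$.

For the second sum, Chernoff's bound and the fact that relative entropy dominates squared Hellinger distance give $\P[\pm\Delta_Q\ge u]\le e^{-u^2}$. So $\E\exp((\Delta_Q)_\pm^2/2)\le2$. Multinomial counts are negatively associated \cite{JP}: for nonnegative functions of distinct counts that are monotone in the same direction, the mean of the product is at most the product of the means. Apply this to the positive and negative parts separately, and use the Cauchy--Schwarz inequality. For any $m$ disjoint cubes,
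\[
\E\exp\Big(\frac14\sum_Q\Delta_Q^2\Big)\le2^m,\qquad\text{so}\qquad\Big\|\Big(\sum_Q\Delta_Q^2\Big)^{1/2}\Big\|_p\le C(\sqrt m+\sqrt p).
\]

Let $a_j$ be the supremum of $|f_Q|$ over $Q\in\mathcal D_{j-1}$. Then $a_{J+1}\le C$. For $j\le J$, we have $a_j\le C2^{-j\min\{s,1\}}$ if $\mathbf e\equiv1$, by \eqref{eq:taylor} and the H\"older condition, and $a_j=0$ otherwise. In both cases $\sum_ja_j\le C$.

Given the past, the part of the second sum over $\mathcal D_{j-1}$ is centered Gaussian. Its variance is at most $a_j^2\sum_Q\Delta_Q^2$, where $Q$ runs over at most $2^{jd}$ active cubes. By Minkowski's inequality, the second sum has $L_p$ norm at most
\[
C\sqrt p\sum_{j=0}^{J+1}a_j\big(2^{jd/2}+\sqrt p\big)\le C(\gamma\sqrt p+p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Combine Lemma \ref{lem:tree}, for $\mathbf e\equiv1$, with Lemma \ref{lem:mesh}.
\end{proof}

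\begin{proof}[Proof of Corollary \ref{cor:ball}]
Apply Theorem \ref{thm:main} to $\Phi=C^{-1}((j+1)^{-1}\Psi_j)_{j\ge0}$, keeping only the cubes inside $[0,1)^d$. Each of the at most $C2^{jd}$ coordinates $\Psi_{j,l}$ satisfies $\|(X_n-Z_n)(\Psi_{j,l})\|_p\le C(j+1)p/\sqrt n$. By \eqref{eq:taylor}, every $h\in\HH$ is a uniformly convergent series $\sum_{j,l}\alpha_{j,l}\Psi_{j,l}$ with $|\alpha_{j,l}|\le C2^{-js}$. Define $Z_n(h)$ by the same series. Since $s>d$,
\[
\big\|\,\|X_n-Z_n\|_\HH\big\|_p\le C\sum_{j\ge0}2^{j(d-s)}(j+1)\frac p{\sqrt n}\le\frac{Cp}{\sqrt n}.
\]
Markov's inequality with $p=1+t$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:residual}]
Write $\tilde r=r(y)-\E[r(y)\mid x]$, using a fixed regular conditional law. By Jensen's inequality, the functions $\E[r(y)\mid x]$ obey the covering bound of $\RR$. So $\{g\tilde r\}$ is VC-type with bound $2M$, and its entropy parameter is at most $C\Lambda_n$. Products of an $M/\sqrt n$-net of $\GG$ and a $1/\sqrt n$-net of $\RR$ form a net as in Lemma \ref{lem:mesh}.

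Lemma \ref{lem:factor} writes each $r$ in the second net as $c_r+\ip{\beta_r}\Phi+\rho_r$, with $\kappa=C(1+\D_n^+(\RR))$. Put $\mathbf e=(\Phi(y)-\E[\Phi(y)\mid x])/2$. Then
\[
g\tilde r=2g\ip{\beta_r}{\mathbf e}+g\tilde\rho_r .
\]
Lemma \ref{lem:tree} bounds the error for the first term. The second term is bounded by $CM\kappa$ and has $L_2(P)$ norm at most $M\kappa/\sqrt n$, so \eqref{eq:bern} applies to it. Lemma \ref{lem:mesh} now gives the inequality.

For a singleton, $D_1\le2$ and $D_k=0$ for $k\ge2$. For a class of variation at most $V$, sort the $k+1$ points in the definition of $D_k$. Column operations of determinant $\pm1$ turn each row into the increments of a function between consecutive points. Each row then has $\ell_1$ norm at most $V$, so $D_k\le V$.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}

\emph{Parts (i) and (ii).} Fix a smooth $\phi$ with compact support in $(0,1)^d$, with $\int\phi=0$ and $\int\phi^2=1$. For $m=2^{jd}$, $j\ge1$, let $\phi_1,\dots,\phi_m$ be its translated and dilated copies on the dyadic cubes of side $2^{-j}$ in the unit cube.

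Let $k\le m$ be a power of two, and let $H$ be a Hadamard matrix of order $m/k$, with rows $H_r$. Let $\mathcal S_{m,k}\subseteq\{\pm1\}^m$ consist of the vectors $(\pm H_r,\dots,\pm H_r)$ made of $k$ blocks, over all rows $r$ and all choices of the $k$ signs. It has at most $2^km$ elements. The matrix $U=\sqrt{k/m}\,\operatorname{diag}(H,\dots,H)$ is orthogonal. For $u\in\R^m$ with blocks $u^1,\dots,u^k$, bounding a maximum below by an average gives
\begin{equation}\label{eq:had}
\max_{\sigma\in\mathcal S_{m,k}}\ip\sigma u=\max_r\sum_{l=1}^k|\ip{H_r}{u^l}|\ge\sqrt{k/m}\,|Uu|_1 .
\end{equation}

Given $n$, take the least $m=2^{jd}\ge10^6n$. Put $Y=(X_n(\phi_l))_l$ and $g=(Z_n(\phi_l))_l$. Then $g\sim\mathsf N(0,I/m)$ and $\E|Y|^2=1$. Since $\int\phi=0$, at most $n$ coordinates of $Y$ are nonzero. The vector $w=\operatorname{sign}(Ug)$ has independent uniform signs, so $\E|U^\top w|_4^4\le3m$. By H\"older's inequality,
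\[
|U(g-Y)|_1\ge\ip w{U(g-Y)}\ge|Ug|_1-n^{1/4}\,|U^\top w|_4\,|Y| .
\]
By Chebyshev's and Markov's inequalities, each of the events
\[
|Ug|_1\ge\sqrt m/2,\qquad|U^\top w|_4^4\le30m,\qquad|Y|^2\le10
\]
has probability at least $0.9$. On their intersection, $|U(g-Y)|_1\ge\sqrt m/4$. By \eqref{eq:had}, with probability at least $0.7$,
\begin{equation}\label{eq:low}
\max_{\sigma\in\mathcal S_{m,k}}\Big|(X_n-Z_n)\Big(\sum_l\sigma_l\phi_l\Big)\Big|\ge\frac{\sqrt k}4 .
\end{equation}

For (i), let $k$ be the largest power of two not exceeding $\log_2m$. Let $\HH$ consist of $0$ and the functions $c\,m^{-s/d}\sum_l\sigma_l\phi_l$, over all $m=2^{jd}$ and $\sigma\in\mathcal S_{m,k}$. For small $c$, this class lies in $\mathcal C^s(1,1)$. Level $m$ contains at most $m^2$ functions, each bounded by $Cm^{-s/d}$. So the covering numbers in the supremum norm are $O(\delta^{-2d/s})$, and $\HH$ is VC-type. Now \eqref{eq:low} gives (i).

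For (ii), take $k=1$ and the factor $m^{-1/v}$. The covering numbers are then $O(\delta^{-v})$, and \eqref{eq:low} gives the bound.

\emph{Part (iii).} Normalize $h$ to have variance $1$ and third central moment $\mu_3>0$. Let $\bar F$ be the standard normal tail function, and let $x=\sqrt{\log n}$. Cram\'er's theorem \cite[Chapter VIII]{Petrov} gives
\[
\P[X_n(h)>x]=\bar F(x)\exp\Big(\frac{\mu_3x^3}{6\sqrt n}+O\Big(\frac{x^4}n\Big)\Big)\Big(1+O\Big(\frac x{\sqrt n}\Big)\Big).
\]
For $\delta=\mu_3x^2/(12\sqrt n)$, we have $\bar F(x-\delta)=\bar F(x)\{1+(1+o(1))x\delta\}$. Hence, under any coupling,
\[
\P[X_n(h)-Z_n(h)\ge\delta]\ge\P[X_n(h)>x]-\bar F(x-\delta)=(1+o(1))\,\bar F(x)\,\frac{\mu_3x^3}{12\sqrt n}.
\]
The right side has order $n^{-1}\log n$, so it exceeds $1/n$ for large $n$. \qed

\end{document}
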